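\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{exam}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\sg}{\sigma}
\newcommand{\lm}{\lambda}
\newcommand{\bV}{\bar V}
\newcommand{\case}[1]{\smallskip\noindent\textbf{#1.}\enspace}
\DeclareMathOperator{\vol}{vol}

\title{\large\bf A CONJECTURE OF FOX AND THE BRIDGE NUMBERS\\[1mm]
OF KNOTS OF GIVEN CROSSING NUMBER}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent By taking a diagram apart one crossing at a time, we prove Fox's
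conjecture that a knot of bridge number $b$ has at least $3(b-1)$ crossings,
with equality only for connected sums of trefoils. We prove the corresponding
statement for links, and show that the largest bridge number of a prime knot
of $n\ge 5$ crossings is $\lfloor (n+1)/3\rfloor$. The estimate does not
depend on the length of twists. For alternating knots it therefore gives a
sharp bound on the bridge number in terms of the second and third coefficients
of the Jones polynomial of the knot and its 2-cable, and a lower bound on the
hyperbolic volume.
\end{abstract}

\tableofcontents

\section{Introduction}

We settle the following conjecture on the crossing number $c$ and the bridge
number $b$.

\begin{theorem}\label{main}
Every knot $K$ satisfies
\[
c(K)\ \ge\ 3\,(b(K)-1)\,,
\]
and equality holds exactly for the unknot and the connected sums of trefoils.
More generally, a non-split link $L$ of $\mu$ components satisfies
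$c(L)+\mu-1\ge 3(b(L)-1)$, and equality holds exactly for the unknot and the
connected sums of trefoils and Hopf links.
\end{theorem}

The conjecture is due to Fox. Its setting goes back to 1950, when Milnor
\cite{Mi} showed that the infimum of the total curvature over a knot type is
$2\pi$ times what is now called the bridge number, and Fox \cite{Fo} began to
compute this infimum. It is recorded as an open problem, together with the
equality case, in \cite[\S4.3]{Mu2}. Murasugi \cite{Mu1} treated the version
for links and proved it for alternating algebraic links. For arbitrary links,
the best estimate we know of in the literature is $c\ge 2(b-1)$, a consequence
of Ohyama's inequality for the braid index \cite{Oh}. Connected sums of Hopf
links attain this estimate. So a proof of the constant $3$ has to take the
number of components into account.

Our approach resembles Stoimenow's determination of the crossing numbers
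of amphicheiral knots \cite{St}. There a hypothetical diagram is rebuilt by
successive attachments, under the control of a few counts which do not see the
length of a twist. These counts come mainly from the second and third
coefficient of the Jones polynomial. The smallest configurations are then
discarded because they contain a closed component. Here the attached objects
are single crossings, and the controlling count is the \emph{excess} of a
tangle diagram (\S\ref{Sdet}). The central fact is that the excess is at
most $2$ (proposition \ref{pex}), and the critical configuration is again
recognized by a closed component (lemma \ref{lring}). The Jones polynomial
itself is not needed for the inequality of theorem \ref{main}. It enters
through the two further applications below.

Some other ingredients have relatives in earlier work. The moves that detach
crossings are close to the coloring moves of Blair, Kjuchukova, Velazquez and
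Villanueva \cite{BKVV} and of Blair, Kjuchukova and Pfaff \cite{BKP}, though
we justify them directly. Charging each step to the vertices it reaches for
the first time is an idea known from spanning trees with many leaves
\cite{KW}.

\emph{Prime knots.} An analysis of the tangles of excess $2$ (\S\ref{Smax})
improves the inequality for prime diagrams (\S\ref{Sprime}). The result is
exact for every crossing number.

\begin{theorem}\label{prime}
Let $L$ be a prime non-split link of $\mu$ components, other than the Hopf
link, the trefoils and the figure-8-knot. Then $3b(L)\le c(L)+\mu$. For each
$n\ge 5$, the largest bridge number of a prime knot of crossing number $n$ is
$\lfloor (n+1)/3\rfloor$.
\end{theorem}

\emph{Twist numbers and the Jones polynomial.} In these inequalities a twist
of any length may be counted as at most three crossings (theorem \ref{ttw}).
For alternating knots, the formulas of \cite{St} and of Dasbach-Lin
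\cite{DL1,DL2} turn this into a bound by coefficients of the Jones polynomial
(corollary \ref{cJ}), and a volume estimate follows (corollary \ref{cvol}).
This is the subject of \S\ref{SJ}.

The proofs of theorems \ref{main} and \ref{prime} are completed in
\S\ref{Smain}.

\section{Basic definitions}\label{Sdef}

Graphs may have loops and multiple edges. For a set $Z$ of vertices of a graph
$H$, let $H[Z]$ be the induced subgraph, and let $\dl(Z)=\dl_H(Z)$ be the
number of edges with exactly one end in $Z$. A \emph{cut edge} is an edge that
lies on no cycle. If $\dl(Z)=2$, we call $Z$ and its complement the
\emph{sides} of a \emph{2-cut}. In a connected graph without cut edges, both
sides of a 2-cut are connected. A graph is \emph{$k$-edge-connected} if
$\dl(Z)\ge k$ for all non-empty proper subsets $Z$.

We regard a link diagram $D$ as a 4-valent graph on the sphere, with $c(D)$
vertices. We call $D$ \emph{prime} if $c(D)\ge2$ and this graph is
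4-edge-connected.

A \emph{tangle} is a properly embedded 1-manifold in a ball. It consists of
\emph{strings} and \emph{closed components}. A \emph{tangle diagram} is drawn
in a disk, and we always require that each connected part of it reaches the
boundary. Its \emph{graph} $H$ has the crossings as vertices and the arcs
between crossings as edges. An arc from a crossing to the boundary is a
\emph{leg}. Legs are not edges, so a vertex with $k$ legs has degree $4-k$.
A vertex without legs is \emph{inner}. The face of $H$ that contains the
boundary circle, and hence all legs, is the \emph{outer face}. The \emph{ends}
of a vertex set $Z$ are its legs together with the $\dl(Z)$ edges leaving it.
Their number is even.

\begin{defi}
Identify the ball of a tangle $T$ with a round ball, so that the distance from
the center is a Morse function on $T$. Let $m(T)$ be the least possible number
of interior local maxima.
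\end{defi}

As for links, one can pull all minima towards the center. So $m(T)\le k$ if
and only if $T$ has a \emph{splitting} of the following kind. The ball is the
union of a smaller ball $N$ and a shell $\partial N\times[0,1]$. The part of
$T$ in $N$ is a trivial tangle. The part in the shell consists of vertical
arcs and at most $k$ further arcs, which are parallel into $\partial N$ along
disjoint disks missing the vertical arcs.

The next lemma is the tangle version of the easy half of Schubert's formula for
connected sums \cite{Sc}.

\begin{lemma}\label{lglue}
Assume a properly embedded disk $\Delta$ meets $T$ in at most one point, and
cuts it into tangles $T_1$ and $T_2$. Then $m(T)\le m(T_1)+m(T_2)$.
\end{lemma}

\begin{proof}
Take optimal splittings of the $T_i$, with inner balls $N_i$. Let $p$ be the
point $\Delta\cap T$ if there is one, and any interior point of $\Delta$
otherwise. Let $\alpha_i$ be the vertical arc from $p$ to $N_i$. If $p\in T$,
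it is a part of $T_i$. Otherwise we may assume that it misses $T_i$ and all
disks of parallelism. After an isotopy, $\Delta$ is so small that the vertical
tubes over it are thin neighborhoods of the $\alpha_i$.

Let $\Delta'\subset\Delta$ be a smaller disk around $p$. The balls $N_1,N_2$
and the two tubes over $\Delta'$ form a ball $N$. The tangle in $N$ is
trivial. Indeed, if $p\in T$, one arc of $N_1$ is joined to one arc of $N_2$
along the core of the tubes, and a strip in the tubes joins their disks of
parallelism. All other arcs keep their disks.

The complement of $N$ is a shell. Outside the tubes over $\Delta$ we keep the
two old product structures. What remains is an annulus times an interval,
disjoint from $T$, and the product structure extends over it. This gives a
splitting of $T$ with $m(T_1)+m(T_2)$ non-vertical arcs in the shell.
\end{proof}

We also need a fact about \emph{outerplanar} graphs, those which can be drawn
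with all vertices on one face.

\begin{lemma}\label{louter}
Let $G$ be outerplanar and 3-edge-connected. Assume all vertices have degree
$3$, except possibly one vertex $y$ of degree $4$. Then $G$ has at most three
vertices, and exactly two if there is no such $y$.
\end{lemma}

\begin{proof}
Assume $G$ has at least four vertices. By 3-edge-connectedness it has no
loops, and every multiple edge is a double edge at $y$. A simple outerplanar
graph on at least four vertices has two non-adjacent vertices of degree at
most $2$ (complete it to a triangulated polygon). So $G$ has two non-adjacent
vertices $x,z$, each lying on a multiple edge. Both are then doubly joined to
$y$, and $\dl(\{x,y,z\})=2$, a contradiction. Finally, a cubic graph has an
even number of vertices.
\end{proof}

\section{Maxima of tangle diagrams}\label{Sdet}

\subsection{Detaching crossings}

\begin{defi}
We consider three \emph{moves} on the graph $H$ of a tangle diagram:
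\begin{enumerate}
\item deleting a cut edge, at cost $0$,
\item deleting a vertex of degree at most $2$, at cost $0$,
\item deleting a vertex of degree $3$, at cost $1$.
\end{enumerate}
A vertex is deleted together with its edges. The first two moves are
\emph{free}. Let $\sg(H)$ be the least total cost of deleting all of $H$.
\end{defi}

Clearly $\sg$ is additive over the connected components of $H$.

\begin{prop}\label{pmoves}
Each move gives again the graph of a tangle diagram, in which the remaining
halves of the deleted edges are legs. If $H$ is the graph of a diagram of $T$,
then $m(T)\le\sg(H)$.
\end{prop}

\begin{proof}
We use induction on the number of vertices and edges. The connected parts of a
diagram can be separated by arcs in the disk, and an arc without crossings has
$m=0$. So by lemma \ref{lglue} we may assume that the diagram is connected. It
suffices to show that $m(T)$ is at most the cost of the first move plus the
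sum of the values of $m$ on the resulting parts.

Let $e$ be a cut edge. Take a regular neighborhood of the part of the diagram
on one side of $e$. One component of its frontier meets the diagram exactly
once, in $e$. By parity it is not a circle, so it is an arc. Cut along this
arc and apply lemma \ref{lglue}.

Let $x$ have degree $3$. Push $x$ along its leg into a collar of the boundary.
All strands in the collar are then radial, except for one arc, which passes
through $x$ and has one maximum. The diagram inside the collar has graph
$H-x$.

Let $x$ have degree at most $2$. If two of its legs are adjacent at $x$, they
cut off a region which is empty by connectedness. Pushing $x$ through this
region into the collar gives a braid there, with no maximum. Otherwise $x$ has
two opposite legs, which separate the disk, and both its edges are cut edges.
Cutting them leaves $H-x$ and a single crossing, for which $m=0$.
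\end{proof}

For a prime link diagram $D$ and a crossing $x$, the complement of a small
disk around $x$ is a tangle diagram with graph $D-x$. We put
\[
\beta(D)\,=\,2+\min_x\,\sg(D-x)\,.
\]
The ball around $x$ contributes two maxima. So the link $L$ of $D$ satisfies
\begin{equation}\label{bbeta}
b(L)\ \le\ \beta(D)\,.
\end{equation}
From now on it is irrelevant which strand passes over at a crossing. We use
the same letter for a tangle diagram and its graph.

\subsection{The excess}

\begin{defi}
A \emph{patch} is a connected tangle diagram $H$ with at least one crossing
and no cut edge. It is \emph{stuck} if all its vertices have degree at least
$3$. Let $u(H)$ be the number of inner vertices and $\mu(H)$ the number of
closed components. The \emph{excess} of $H$ is
\[
\eps(H)\,=\,3\sg(H)-u(H)-\mu(H)\,.
\]
\end{defi}

\begin{exam}
Cut open an edge of the standard diagram of the Hopf link or of the trefoil.
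This gives a patch with $\sg=1$, and with $(u,\mu)=(0,1)$ or $(1,0)$
respectively. Both patches have excess $2$.
\end{exam}

\begin{lemma}\label{lring}
Let $H$ be a stuck patch with no inner vertex on the outer face. Then the
boundary of the outer face is a closed component. In particular,
$u(H)+\mu(H)\ge 1$ for every stuck patch.
\end{lemma}

\begin{proof}
A vertex $x$ on the outer face has degree $3$. If two of its three corners
were in the outer face, the edge between them would be a cut edge. So only the
corner containing the leg is in the outer face. The two edges bounding this
corner are opposite at the crossing $x$. Thus the boundary of the outer face
goes straight through every crossing it meets.
\end{proof}

Let $H$ be a patch and $Z$ a set of its vertices. We write $u_H(Z)$ for the
number of inner vertices of $H$ in $Z$, and $\mu(Z)$ for the number of closed
components \emph{lying in} $Z$, that is, having all their crossings in $Z$.

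Suppose we apply free moves to a tangle diagram as long as possible. The
components that remain are stuck patches, which we call its \emph{pieces}.
They are induced subgraphs, and we identify them with their vertex sets.

Let $X_1,\dots,X_r\subset Z$ be the pieces of some tangle diagram which is an
induced subgraph of $H[Z]$. A vertex of $X_i$ has at most one leg in $X_i$. So
the $\dl_H(X_i)$ edges leaving $X_i$ start at distinct inner vertices of $H$,
and $u(X_i)=u_H(X_i)-\dl_H(X_i)$. It follows that
\begin{equation}\label{slack}
\lm\ :=\ u_H(Z)+\mu(Z)-3\sum_{i=1}^r\sg(X_i)\ =\
f+g+\sum_{i=1}^r\bigl(\dl_H(X_i)-\eps(X_i)\bigr)\,.
\end{equation}
Here $f$ counts the inner vertices of $H$, and $g$ the closed components,
which lie in $Z$ but in no piece.

We use \eqref{slack} in two situations. In the first, $Z$ is the whole vertex
set, $x$ is a vertex with a leg, and the $X_i$ are the pieces of $H-x$. We
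then write $\lm(x)$ for $\lm$. By the definition of $\sg$,
\begin{equation}\label{vertex}
\eps(H)\le 3-\lm(x)\ \text{ if }\deg x=3\,,\qquad
\eps(H)\le -\lm(x)\ \text{ if }\deg x\le 2\,.
\end{equation}
The second situation is that of a 2-cut.

\subsection{Cuts of two edges}

Let $Y,Z$ be the sides of a 2-cut $\{e,e'\}$ of a patch $H$, and assume that
$Y$ has a leg. Then $Y$ lies in the outer face of $H[Z]$. So $H[Z]$ is a
tangle diagram, with $e$ and $e'$ as additional legs. We write $\lm(Z)$ for
the number \eqref{slack} formed with its pieces.

Let $Y^\circ$ be the diagram obtained from $H$ by replacing $Z$, together with
its legs and $e,e'$, by a single edge $e^\circ$ that follows a path through
$Z$. This is a patch. Its vertices have the same degrees as in $H$.

We call a side a \emph{through side} if the strand entering it along $e$
leaves it along $e'$. A side without legs is always a through side.

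\begin{lemma}\label{lcut}
Assume $Y$ has a leg. If $Z$ is a through side, or $Y$ is not, then
\[
\eps(H)\ \le\ \eps(Y^\circ)-\lm(Z)\,.
\]
\end{lemma}

\begin{proof}
We first show that $\sg(H)\le\sg(Y^\circ)+\sg(H[Z])$. Copy on $H$ an optimal
sequence of moves for $Y^\circ$. As long as $e^\circ$ is present, the vertices
of $Y$ have the same degrees in both graphs, and a cut edge other than
$e^\circ$ is a cut edge in $H$ too. At some moment $e^\circ$ disappears,
either with one of its endpoints or as a cut edge. The corresponding move in
$H$ removes at least one of $e,e'$. If the other remains, it is a cut edge,
and we delete it. Now $H[Z]$ is split off, and the rest of the sequence can be
copied unchanged.

Next, $u(H)=u(Y^\circ)+u_H(Z)$. We also have $\mu(H)=\mu(Y^\circ)+\mu(Z)$. For
if $Z$ is a through side, the closed components of $Y^\circ$ correspond to
those of $H$ that meet $Y$. If $Y$ is not a through side, then none of
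$e,e',e^\circ$ lies on a closed component. The claim follows.
\end{proof}

\subsection{Estimating the excess}

\begin{prop}\label{pex}
Every patch $H$ has $\eps(H)\le2$. If $H$ is not stuck, then $\eps(H)\le 0$.
\end{prop}

\begin{proof}
We use induction on the number of vertices. In both situations above, the
pieces $X_i$ are smaller than $H$, so $\eps(X_i)\le 2\le\dl_H(X_i)$. Hence all
terms on the right of \eqref{slack} are non-negative.

\case{Case 1} $H$ has a vertex $x$ of degree at most $2$. Then
$\eps(H)\le-\lm(x)\le0$.

\case{Case 2} $H$ is stuck and has a 2-cut. If one side has no legs, call it
$Z$. If both have legs, let $Z$ be a through side if there is one, and either
side otherwise. Lemma \ref{lcut} applies and gives
$\eps(H)\le\eps(Y^\circ)\le 2$.

\case{Case 3} $H$ is stuck and 3-edge-connected. Let $x$ be a vertex with a
leg. If $H-x$ has a piece $X$, then $\lm(x)\ge\dl_H(X)-\eps(X)\ge1$. If it has
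none, then $\lm(x)=u(H)+\mu(H)\ge1$ by lemma \ref{lring}. In both cases
\eqref{vertex} gives $\eps(H)\le 2$.
\end{proof}

Thus the terms on the right of \eqref{slack} are always non-negative. We use
this below without further mention.

\section{Patches of maximal excess}\label{Smax}

Proposition \ref{pex} is enough for the inequality of theorem \ref{main} (see
remark \ref{rfox}). For the equality case and for theorem \ref{prime}, we need
to know something about patches of excess $2$.

\begin{defi}
A patch is \emph{plain} if every non-empty set of vertices has at least $4$
ends, and every set of three vertices has at least $6$ ends. An \emph{ear} of
a patch is a set $E$ of two vertices, each with one leg, such that $\dl(E)=2$.
\end{defi}

The two vertices of an ear are joined by a double edge. Pieces obtained from a
plain patch are plain, since the number of ends of a set does not change.

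\begin{lemma}\label{lear}
Let $H$ be a plain patch with $\eps(H)=2$. Let $Z$ be minimal under inclusion
among the non-empty vertex sets with $\dl(Z)\le 2$, the whole vertex set being
allowed. Then $Z$ is an ear. Consequently, each side of a 2-cut contains an
ear, and $H$ has two disjoint ears.
\end{lemma}

\begin{proof}
The last sentence follows from the first claim, because the complement of an
ear is a side of a 2-cut. We use induction on the number of vertices. By
proposition \ref{pex}, $H$ is stuck. Since $H$ is plain, $Z$ has a leg. For
every vertex $x\in Z$ with a leg, \eqref{vertex} gives
\begin{equation}\label{le1}
\lm(x)\le 1\,.
\end{equation}

\case{Step 1} \emph{Every piece $X$ of $H-x$ that meets $Z$ has
$\dl_H(X)\ge3$.}

If $X\subset Z$, this is the minimality of $Z$. Otherwise $Z$ is a side of a
2-cut, and $X$, having no cut edge, contains both edges of this cut. Then all
edges leaving $C=Z\setminus X$ end in $X$. Since $C$ is a non-empty proper
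subset of $Z$, we get $\dl_H(X)\ge\dl_H(C)\ge3$.

\case{Step 2} \emph{One can choose $x$ so that no piece of $H-x$ meets $Z$.}

Assume that for our first choice of $x$ a piece $X$ meets $Z$. By
\eqref{slack}, \eqref{le1} and step 1, it is the only such piece, and
\[
\dl_H(X)=3\,,\qquad\eps(X)=2\,,\qquad f=0\,.
\]
So the induction hypothesis applies to $X$, and all vertices of
$C=Z\setminus X$ have legs. We claim that $X$ has an ear $E\subset Z$ one of
whose vertices has a leg in $H$.

If $X\subset Z$, take two disjoint ears of $X$. They have four legs in $X$,
and at most three of these are edges of $H$. So one of the two ears will do.

If $X\not\subset Z$, then $X\cap Z$ is a side of a 2-cut of $X$, and contains
an ear $E$ of $X$. The complement of $C$ in $H$ is the union of $X$ and the
complement of $Z$. So it is connected, and it has a leg because $H$ is plain.
Contract it to one vertex. Since $\dl_H(C)=3$, we obtain a cubic outerplanar
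graph, which is 3-edge-connected by the minimality of $Z$. Lemma \ref{louter}
gives $C=\{x\}$. If neither vertex of $E$ had a leg in $H$, both would be
joined to $x$. Then $E\cup\{x\}$ would have only $4$ ends, which is excluded.
This proves the claim.

Write $E=\{x',y'\}$, where $x'$ has a leg in $H$. Then $y'$ is an inner vertex
of $H$. Otherwise $\dl_H(E)=2$, although $E$ is a proper subset of $Z$. In
$H-x'$ the vertex $y'$ has degree $2$, so it lies in no piece. Thus $f\ge1$
for $x'$. By \eqref{le1} and step 1, no piece of $H-x'$ meets $Z$.

\case{Step 3} By step 2 and \eqref{le1}, we have
\[
u_H(Z)+\mu(Z)\ \le\ f+g\ \le\ 1\,.
\]
Let $G=H$ if $Z$ is the whole vertex set, and $G=Z^\circ$ otherwise. Then $G$
is a stuck patch with at most one inner vertex. It is 3-edge-connected. For in
a partition of $Z$ into two non-empty sets, one set $S$ contains at most one
end of $e^\circ$, and then $\dl_G(S)=\dl_H(S)\ge3$.

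Assume first that all vertices of $G$ lie on the outer face. By lemma
\ref{louter}, $Z$ has at most three vertices. If it has three, one of them is
inner and $Z$ has at most $4$ ends, which is excluded. As $Z$ has at least $4$
ends and $H$ is stuck, the only possibility left is two vertices with legs and
$\dl(Z)=2$. So $Z$ is an ear.

Assume now that $G$ has a vertex off the outer face. This vertex is inner, so
$u_H(Z)=1$ and $\mu(Z)=0$. By lemma \ref{lring}, $G$ has a closed component.
It does not lie in $Z$, so $G=Z^\circ$ and the component contains $e^\circ$.
Thus $Z$ is a through side. The other side has a leg, since $H$ is plain. By
\eqref{slack}, $\lm(Z)$ is non-negative and congruent to $1$ modulo $3$. Lemma
\ref{lcut} now gives $\eps(H)\le 2-1$, a contradiction.
\end{proof}

\begin{corr}\label{cear}
A plain patch of excess $2$ has a double edge. If it has exactly four legs,
then it has a double edge at whose vertices a string crosses a closed
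component.
\end{corr}

\begin{proof}
The first claim is immediate. Let $E$ be an ear. Its complement has a leg, so
$e^\circ$ lies on the outer face of $E^\circ$. By lemma \ref{lring}, $e^\circ$
and one of the two edges of $E$ form a closed component of $E^\circ$. So the
other edge and the two legs of $E$ form a string. If there are only four legs,
two disjoint ears account in this way for all strings. The second strand
passing through an ear is then part of a closed component.
\end{proof}

\section{Prime diagrams}\label{Sprime}

Let $D$ be a prime diagram with $c$ crossings and $\mu$ components. Remove a
crossing $x$, then delete $j\in\{0,1\}$ vertices of degree $3$, and let
$X_1,\dots,X_r$ be the pieces of what remains. Let $W$ be the set of crossings
in no piece, and $g$ the number of link components lying in no piece. Every
component passing through $W$ is counted by $g$, so $g\ge1$. The count in
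\eqref{slack}, with all vertices inner, gives
\begin{equation}\label{start}
c+\mu-3\beta(D)\ \ge\ |W|+g+\sum_{i=1}^r\bigl(\dl_D(X_i)-\eps(X_i)\bigr)-6-3j\,.
\end{equation}
Each $\dl_D(X_i)$ is even and at least $4$. So each term of the sum is at
least $2$.

\begin{rem}\label{rfox}
With $j=0$ and any $x$, we already obtain $3\beta(D)\le c+\mu+2$ if $r\ge1$.
If $r=0$, the same holds because $\beta(D)=2$ and $c+\mu\ge4$. This is the
inequality of theorem \ref{main} for prime diagrams.
\end{rem}

\begin{prop}\label{pprime}
Every prime diagram $D$ satisfies $3\beta(D)\le\max(6,\,c+\mu)$.
\end{prop}

\begin{proof}
Assume $\beta(D)\ge3$. Then $r\ge1$ whenever $j=0$. We choose $x$ and $j$ so
that the right side of \eqref{start} is non-negative. In the first three cases
we take $j=0$.

\case{Case 1} Some set of three crossings has $\dl=4$. It spans four edges,
among which there is no loop and no triple edge. So it consists of $x,y$
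joined by a double edge, and a vertex $z$ with two edges to $\{x,y\}$. After
$x$ is removed, $y$ and $z$ are deleted by free moves. The right side of
\eqref{start} is at least $3+1+2-6=0$.

\smallskip
From now on we exclude case 1. Then all pieces are plain.

\case{Case 2} There is a double edge $xy$ at whose vertices two different
components cross. Removing $x$, we have $x,y\in W$ and $g\ge2$. The right side
is at least $2+2+2-6=0$.

\case{Case 3} There is a double edge $xy$, but none as in case 2. By corollary
\ref{cear}, a piece with $\dl_D=4$ has $\eps\le1$. So each term of the sum is
at least $3$. Removing $x$, we find that the right side is at least
$2+1+3-6=0$.

\case{Case 4} There is no double edge. By corollary \ref{cear}, all pieces
have $\eps\le1$. By Euler's formula, $D$ has a triangular face $xyz$. Remove
$x$ and delete $y$, so that $j=1$. Then $z$ has degree $2$, and $|W|\ge3$. We
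must show that
\[
|W|+g+\sum_{i=1}^r\bigl(\dl_D(X_i)-1\bigr)\ \ge\ 9\,.
\]
This is clear if $r\ge2$, or if $r=1$ and $\dl_D(X_1)\ge6$.

Let $r=1$ and $\dl_D(X_1)=4$. Then $W$ spans $2|W|-2$ edges. In a simple graph
this is impossible for $|W|=3$. For $|W|=4$ the graph on $W$ would be
complete, and contracting $X_1$ would give a planar $K_5$. So $|W|\ge5$, which
suffices.

Let $r=0$. Then we need $c+\mu\ge9$. The only simple 4-valent planar graph
with fewer than $8$ vertices is the octahedron (see \cite{Co}). It is the
projection of the Borromean rings, and has $c=6$ and $\mu=3$.
\end{proof}

\section{Twist numbers and the Jones polynomial}\label{SJ}

\subsection{Shortening twists}

Let $D$ be a prime diagram, and exclude the standard projections of the
$(2,n)$-torus links, for which $b\le2$. The double edges of $D$ then form
disjoint chains. A \emph{twist} is the set of crossings of a maximal chain, or
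a single crossing on no double edge. Let $t(D)$ be the number of twists. As in
\cite[\S9.4]{St}, we normalize the length of long twists, keeping its parity.

\begin{defi}
Let $D^*$ be obtained from $D$ by shortening every twist of more than three
crossings to two or three crossings, according to its parity. Put
$c^*(D)=c(D^*)$.
\end{defi}

\begin{theorem}\label{ttw}
If $D$ is a prime diagram of a link $L$ with $\mu$ components and $b(L)\ge3$,
then
\[
3b(L)\ \le\ c^*(D)+\mu\,.
\]
\end{theorem}

\begin{proof}
The graph $D^*$ is a contraction of $D$, so it is prime, and it has $\mu$
components. By \eqref{bbeta} and proposition \ref{pprime}, it suffices to show
$\beta(D)\le\beta(D^*)$.

One recovers $D$ from $D^*$ by replacing some double edges $xy$ by longer
chains of double edges. Copy on $D$ an optimal choice of first crossing and of
moves for $D^*$. While both $x$ and $y$ are present, the chain affects neither
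the degrees of the old vertices nor the cut edges. Once one of $x,y$ is gone,
the new vertices of the chain are deleted one after the other by free moves.
\end{proof}

\subsection{Alternating knots}

Let $V_0,V_1,V_2$ be the first three coefficients of the Jones polynomial,
counted from the minimal degree, and $\bV_0,\bV_1,\bV_2$ those counted from
the maximal degree. Let $D$ be a reduced alternating diagram of a prime knot
$K$, and $D_2$ its blackboard framed 2-cable. The $A$- and $B$-state graphs of
$D$ are its two checkerboard graphs.

Let $e$ be the number of pairs of vertices of the $A$-graph that are joined by
a multiple edge. Let $\triangle$ be the number of triangles in this graph
after multiple edges are made simple. Stoimenow \cite[\S\S3.3--3.4]{St} proved
(see also \cite{DL2})
\[
V_0V_2(D)=\binom{|V_1(D)|+1}{2}+e-\triangle\,,\qquad
V_0V_2(D_2)=\binom{|V_1(D)|}{2}+1-\triangle\,.
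\]
Hence
\begin{equation}\label{ee}
e\ =\ V_0V_2(D)-V_0V_2(D_2)-|V_1(D)|+1\,.
\end{equation}
The corresponding number $\bar e$ for the $B$-graph is given by the same
formula in the $\bV_i$.

\begin{corr}\label{cJ}
Let $K$ be a prime alternating knot with $b(K)\ge3$, and put
$T_1=|V_1|+|\bV_1|$. Then
\[
3b(K)\ \le\ T_1+2(e+\bar e)+1\qquad\text{and}\qquad b(K)\ \le\ T_1\,,
\]
with $e$ and $\bar e$ as in \eqref{ee}.
\end{corr}

\begin{proof}
After flypes we may assume that $D$ is twist reduced. Then $t(D)=T_1$ by
\cite{DL1}. The twists of at least two crossings are exactly the multiple
edges of the two checkerboard graphs, so there are $e+\bar e$ of them. Thus
$c^*(D)\le T_1+2(e+\bar e)\le 3T_1$, and we apply theorem \ref{ttw}.
\end{proof}

\begin{exam}
An alternating pretzel knot with $r\ge3$ columns, each of at least two
crossings, has $T_1=e+\bar e=r$. Its bridge number is $r$ by \cite{BZ}. So
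both estimates give the exact bridge number, however long the columns are.
\end{exam}

A linear lower bound on the volume of alternating knots in terms of the bridge
number was given in \cite{BKVV}. We obtain the following one, where
$v_8\approx3.66$ is the volume of the regular ideal octahedron.

\begin{corr}\label{cvol}
A hyperbolic alternating knot $K$ satisfies
$\vol(K)\ge\frac{v_8}{2}\,(b(K)-2)$.
\end{corr}

\begin{proof}
For a twist reduced alternating diagram $D$ of $K$, one has
$\vol(K)\ge\frac{v_8}{2}(t(D)-2)$ by \cite{La,AST}. Now use corollary
\ref{cJ}.
\end{proof}

\section{Proof of main results}\label{Smain}

\subsection{Examples}\label{Sex}

For $r\ge2$ consider the pretzel links
\[
P(2,3,\dots,3)\,,\qquad P(2,3,\dots,3,1)\,,\qquad P(4,3,\dots,3)\,,
\]
each with $r-1$ entries equal to $3$. They are knots, because exactly one
entry is even. Their standard diagrams are prime, reduced and alternating. So
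the knots are prime \cite{Me}. The diagrams are adequate, hence of minimal
crossing number \cite{Th}, and they have $3r-1$, $3r$ and $3r+1$ crossings.

The bridge number of each of these knots is $r$. For $r=2$ they are rational
knots. For $r\ge3$ they are Montesinos knots with $r$ non-integral tangles,
and such knots have bridge number $r$ by Boileau-Zieschang \cite{BZ}. Thus for
every $n\ge5$ some prime knot of crossing number $n$ has bridge number
$\lfloor(n+1)/3\rfloor$.

\subsection{Concluding part}

\begin{proof}[Proof of theorem \ref{prime}]
Let $D$ be a minimal crossing diagram of $L$. It is connected. If it had a
2-cut, one side would represent an unknotted arc, and could be replaced by an
arc without crossings. So $D$ is prime. The only non-trivial non-split links
with $c+\mu\le5$ are the ones we excluded. Hence \eqref{bbeta} and proposition
\ref{pprime} give $3b(L)\le c(L)+\mu$. For knots the examples of \S\ref{Sex}
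attain the resulting bound.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We show by induction on $c(D)$ that every diagram $D$ of a non-split link $L$
satisfies
\begin{equation}\label{final}
3\,(b(L)-1)\ \le\ c(D)+\mu-1\,,
\end{equation}
and that equality forces $L$ to be one of the links listed. If $c(D)\le1$,
then $L$ is the unknot.

Let $D$ be prime. Then $c(D)+\mu\ge4$, since the only prime projection with
two crossings has two components. By \eqref{bbeta} and proposition
\ref{pprime}, the inequality \eqref{final} holds, and it is strict unless
$c(D)+\mu=4$ and $b(L)=2$. In that case $L$ is a Hopf link or a trefoil.

Otherwise $D$ is a connected sum of diagrams $D_1,D_2$ with fewer crossings.
Their links $L_1,L_2$ are non-split. The right side of \eqref{final} is
additive, and $b(L)-1\le(b(L_1)-1)+(b(L_2)-1)$. So \eqref{final} follows by
induction, and equality for $D$ implies equality for both $D_i$.

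Conversely, let $L$ be a connected sum of $p$ trefoils and $q$ Hopf links.
Then $\mu=q+1$ and $c(L)\le 3p+2q$. Since $b-1$ is additive under connected
sum (see \cite{Sc}, and \cite{Do} for links), we have $b(L)-1=p+q$. So
equality holds.
\end{proof}

Theorem \ref{main} describes all its extremal links. We do not have such a
description for theorem \ref{prime}.

\begin{question}
Which prime knots satisfy $c(K)=3b(K)-1$? Are they all arborescent?
\end{question}

\end{document}
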